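\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\FT}{\mathcal F_K^{\le T}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\Avg}{Avg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\PGL}{PGL}

\title[The average number of $S$-integral points is zero]{The average number of $S$-integral points on elliptic curves is zero, uniformly in $S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field. We prove that, among the elliptic curves over $K$ of height at most $T$, all but a proportion $O(T^{-\delta})$ have no affine point whose denominator has radical at most $T^\delta$. Thus almost all curves have no $S$-integral point, even when $S$ grows with $T$ and is chosen after the curve. We deduce that the $k$-th moment of the number of such points tends to zero, with a power saving, for every $k\le 5.78$. The proof combines Mordell's quartic with a gap principle which compares solutions of different Thue--Mahler equations.
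\end{abstract}

\maketitle

\section{Introduction}

Mordell and Siegel showed that a nonsingular equation $y^2=x^3+Ax+B$ has finitely many integral solutions. Mahler showed that this survives when finitely many primes are allowed in the denominators. For a typical equation one expects no such solutions at all, although a typical equation should have infinitely many rational solutions half of the time.

Alp\"oge \cite{Al} proved that over $\Q$ the average number of integral points is less than $66$, and that the $k$-th moment is bounded for $k\le\log_35$. Alp\"oge and Ho \cite{AH} bounded the moments of order $k\le\log_25$ of the number of $S$-integral points, for every number field and every fixed $S$, and stated the expectation that these moments are zero. Both arguments bound the number of points in each descent class, and neither shows that a typical class contains none. The difficulty is that a solution might have exponentially many digits. In this paper we show that such solutions are rare, over every number field and simultaneously for all sets $S$ up to a size growing with the height.

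To state the results, fix a number field $K$ of degree $n$. Let $\FT$ be the set of nonsingular models $E=E_{A,B}:y^2=x^3+Ax+B$ with $A,B\in\OO_K$ such that $|A|\le T^2$ and $|B|\le T^3$ in every complex embedding. Then $\#\FT\asymp T^{5n}$. For a ring $R\subseteq K$ let $E(R)$ be the set of solutions $(x,y)\in R^2$, except that $E(K)$ denotes the Mordell--Weil group. Put
\[
E\langle Z\rangle:=\bigcup_{1\le N\le Z}E(\OO_K[1/N]).
\]
This set contains the $S$-integral points for every set of primes $S$ with $\prod_{\mathfrak p\in S}\Nm\mathfrak p\le Z$. No bound is placed on the exponents in the denominator or on the height of the point. Finally let $b_0=0.2782\ldots$ be the constant in Theorem \ref{HV} below, and let $k_0:=(\log5)/b_0=5.784\ldots$.

\begin{thm}\label{main}
Let $0<k<k_0$. There is a $\delta=\delta(K,k)>0$ such that
\[
\Avg_{E\in\FT}\big((\#E\langle T^\delta\rangle)^k\big)\ll_{K,k}T^{-\delta}.
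\]
\end{thm}

The heart of the matter is the following statement. Its proof uses no information about the distribution of ranks.

\begin{thm}\label{density}
There is a $\delta=\delta(K)>0$ such that $E\langle T^\delta\rangle=\emptyset$ for all but $O_K(T^{5n-\delta})$ of the curves $E\in\FT$.
\end{thm}

These bounds pass to any subfamily of positive density, such as the quasiminimal models of \cite{Al}. They also pass to the ordering of \cite{AH} by a product over the infinite places, since scaling by a unit balances a model without changing its number of $S$-integral points. Keeping $S$ fixed, we obtain the expectation of Alp\"oge and Ho throughout the range of their theorem and beyond it.

\begin{cor}\label{fixed}
For every number field $K$, finite set of primes $S$, and $0<k<k_0$, the $k$-th moment of $\#E(\OO_{K,S})$ over $\FT$ tends to $0$.
\end{cor}

The uniformity in $S$ gives information about every rational point of almost every curve.

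\begin{cor}\label{primes}
There is a $\delta>0$ such that the following holds for all but $O(T^{5-\delta})$ of the curves in $\mathcal F_\Q^{\le T}$. For every nonzero $P\in E(\Q)$, the denominator of $x(P)$ has radical greater than $T^\delta$, and has a prime factor greater than $\frac\delta2\log T$.
\end{cor}

One would like Corollary \ref{fixed} for all $k$, and we do not prove this. We do show that what remains is exactly a pointwise bound of the kind conjectured by Schmidt \cite{Sc}; see \cite{Am} for recent work on that conjecture.

\begin{cor}\label{schmidt}
For given $K$ and $S$, the following are equivalent.
\begin{enumerate}
\item Every positive moment of $\#E(\OO_{K,S})$ over $\FT$ tends to $0$.
\item Every such moment is bounded.
\item $\max_{E\in\FT}\#E(\OO_{K,S})\le T^{o(1)}$.
\end{enumerate}
\end{cor}

Our exponents $\delta$ are small, and we have not optimized them. The first moment is $\gg T^{-n/2}$, as one sees by choosing $x,y,A$ and solving for $B$.

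Section \ref{prelim} fixes notation, states the results we quote, and sketches the argument. Section \ref{proofdensity} proves Theorem \ref{density}. Section \ref{proofmain} deduces Theorem \ref{main} and the corollaries.

\section{Acknowledgements}

The argument borrows several ideas. The quartic attached to a point is Mordell's, and was used for this problem in \cite{Ki,AH}. Its reduction follows Birch and Swinnerton-Dyer \cite{BSD}, and our treatment of the cusp is a crude form of that of Bhargava and Shankar \cite{BS2}. The determinants are modelled on those of Bombieri and Pila \cite{BP}, and on Heath-Brown's version for points near a curve \cite{HB}. The use of high multiplicities and a Wronskian comes from the Thue--Siegel method and from the theory of $G$-functions \cite{Bo}. Sorting solutions by the share of the approximation taken by each place is Mahler's device.

\section{Notation, previous results, and outline of the argument}\label{prelim}

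\subsection{Notation}

Implied constants may depend on $K$. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, the field $\C_v$ is a completed algebraic closure of $K_v$, and $n_v:=[K_v:\Q_v]/n$. We write $\|\beta\|_v:=\max(1,|\beta|_v)$, so that the absolute height is $h(\beta)=\sum_vn_v\log\|\beta\|_v$. The norm from $K$ to $\Q$ is $\Nm$. For a real parameter $X$ (or $T$) we put $X_v:=X$ if $v\mid\infty$ and $X_v:=1$ otherwise. \emph{In an estimate at a single place, implied constants equal $1$ when the place is finite.}

We use the product formula as follows. Suppose $\theta\in\overline K^\times$ satisfies $|\iota\theta|_v\le M_v$ for all $v$ and all $K$-embeddings $\iota:\overline K\to\C_v$, with almost all $M_v=1$. Then $\sum_vn_v\log M_v\ge0$.

For fixed $c\ge1$ and $1\le N\le X^c$ we have, uniformly as $X\to\infty$,
\begin{equation}\label{smooth}
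c^{\omega(N)}=X^{o(1)},\qquad\#\{1\le m\le X^c:\ p\mid m\Rightarrow p\mid N\}=X^{o(1)}.
\end{equation}
Indeed the second quantity is at most $X^{c\sigma}\prod_{p\mid N}(1-p^{-\sigma})^{-1}$ for each $\sigma>0$.

\subsection{Previous results}

The closest earlier results are those of \cite{Al,AH} described above. Kim \cite{Ki} gave another proof that the first moment over $\Q$ is bounded. For quadratic twists of a fixed curve, vanishing of moments has been studied by Chan \cite{Ch}, Browning and Chan \cite{BC}, and Choi \cite{Choi}. For Thue equations, Akhtari and Bhargava \cite{AB} proved that a positive proportion fail the integral Hasse principle, and Faye \cite{Fa} showed that almost all have no small solution. A density-zero statement for a fixed right-hand side over $\Z$ is announced in \cite{An}. We use none of these results.

Our main external inputs are the next three theorems.

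\begin{thm}[Baker's method; Bugeaud--Gy\H{o}ry \cite{BG}]\label{baker}
Let $K'$ be a number field of degree at most $d$, and let $N'\ge2$ be divisible by every prime ramified in $K'$. If $z$ and $1-z$ are units of $\OO_{K'}[1/N']$, then $h(z)\le (N')^{O_d(1)}$.
\end{thm}

The bound of \cite{BG} is polynomial in the largest prime factor of $N'$, in the regulator of $\OO_{K'}[1/N']$, and in $\sigma^\sigma$, where $\sigma\le d(1+\omega(N'))$ is the number of places involved. Each of these is at most $(N')^{O_d(1)}$, which gives the form stated.

\begin{thm}[Helfgott--Venkatesh {\cite[Theorem 3.8 with $t=0$]{HV}}]\label{HV}
Put $a=1/\sqrt3-1/2$ and $b_0=(1+a)\log(1+a)-a\log a$, and let $b>b_0$. Let $E$ be an integral Weierstrass model over $K$, and let $S$ contain the infinite places and the primes dividing its discriminant. For $h_0\ge1$, the number of $S$-integral points of canonical height at most $h_0$ is at most
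\[
O_{K,b}(1)^{\#S}(1+\log h_0)^2e^{b\rank E(K)}.
\]
\end{thm}

\begin{thm}[Bhargava--Shankar \cite{BS5}; Bhargava--Shankar--Wang \cite{BSW}]\label{selmer}
Order the isomorphism classes of elliptic curves over $K$ by $H=\prod_v\max(|A|_v^{1/4},|B|_v^{1/6})^{nn_v}$. Then the $5$-Selmer group has bounded average size. In particular $\sum_{H\le Z}5^{\rank E(K)}\ll Z^{10}$.
\end{thm}

We also use Merel's theorem \cite{Me} that $\#E(K)_{\rm tors}\ll1$, and reduction theory for $\PGL_2$ in the form stated in the proof of Lemma \ref{descent}.

\subsection{Sketch of the proof}

An $S$-integral point gives a binary quartic form $F(U,V)$, usually with coefficients of size about $T$, which takes a unit value outside $S$ at some $\beta\in\mathbb P^1(K)$. Thus $\beta$ approximates roots of $F$, at the places of $S$, with total exponent $4$.

We cut the set of forms into short progressions $F+qsV^4$, $0\le s<Y$, where $Y$ is a small power of $T$. The integer $q$ is chosen so that, at each place of $S$, the roots vary with $s$ slowly enough to match the quality of the approximation there. Since $s$ is so small, polynomials of high degree in $s$ cost little height.

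If the solutions $\beta_s$ in a progression have height $O(\log T)$, a determinant shows that they are values of one rational function of bounded degree. There are then few of them by \eqref{smooth}. For larger heights the degree needed may exceed $Y$, and there are too few conditions to impose. We then use Siegel's identity, which moves the targets to the fixed points $0,1,\infty$. Because these do not vary with $s$, each solution can be made to impose conditions of arbitrarily high order. It follows that a progression contains very few solutions of comparable height, however large that height is. Theorem \ref{baker} is needed here only to show that there are $O(\log T)$ ranges of heights.

\section{Proof of Theorem \ref{density}}\label{proofdensity}

Let $\QQ(X)$ be the set of forms $F=\sum_{i=0}^4a_iU^{4-i}V^i$ over $\OO_K$ with $|a_i|_v\le X$ for all $v\mid\infty$. Put $f(t):=F(t,1)$ and $\Theta(F):=a_0\disc F$, which has degree $7$ in the coefficients. Call $F$ \emph{$N$-soluble} if $\Theta(F)\ne0$ and there is a nonzero $(u,w)\in K^2$ with
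\begin{equation}\label{soluble}
|F(u,w)|_v=\max(|u|_v,|w|_v)^4\qquad\text{for all }v\nmid N\infty.
\end{equation}

\begin{prop}\label{thue}
There are $\eps,\delta_1>0$ such that, uniformly for $1\le N\le X^\eps$, the number of $N$-soluble forms in $\QQ(X)$ is $O(X^{5n-\delta_1})$.
\end{prop}

We prove this first, and return to curves in \S\ref{conclusion}. Until then $X$ is large, $N\le X^\eps$, and $S$ is the set of places dividing $N\infty$. By \eqref{smooth}, $O(1)^{\#S}=X^{o(1)}$.

\subsection{Local estimates}

For $\beta\in\C_v$ with $f(\beta)\ne0$, put
\[
\lambda_v(\beta):=\log^+\big(X_v\|\beta\|_v^4/|f(\beta)|_v\big).
\]

\begin{lem}\label{local}
There is an absolute integer $C\ge2$ with the following property. Let $F\in\QQ(X)$ have $\Theta(F)\neq0$, and put $\theta=|\Theta(F)|_v/X_v^7$. Define $\Gamma_v(F)=\theta^{-C}$ if $v$ is finite, and $\Gamma_v(F)=(C/\theta)^C$ otherwise.
\begin{enumerate}
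\item If $\beta\in\C_v$ and $f(\beta)\ne0$, then some root $\alpha$ of $f$ satisfies
\[
|\beta-\alpha|_v\le\Gamma_v(F)e^{-\lambda_v(\beta)}\|\beta\|_v.
\]
\item On the disc $|z|_v<X_v/\Gamma_v(F)$, the four roots of $f(t)+z$ are distinct, are given by convergent power series in $z$, and are bounded by $\Gamma_v(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Divide $f$ by $X_v$. Then $|a_0|_v\gg\theta$ and $|\disc F|_v\gg\theta$, so the roots are $\ll\theta^{-1}$. The product expression for the discriminant shows that they are $\gg\theta^6$ apart. The three roots other than the one nearest to $\beta$ are therefore at distance $\gg\theta^7\|\beta\|_v$ from $\beta$. Factoring $f(\beta)$ gives (1).

At a root $\alpha$ we have $|f'(\alpha)|_v\gg\theta^{19}$, while the higher Taylor coefficients are $\ll\theta^{-2}$. So the linear term dominates on an open disc of radius $\asymp\theta^{21}$ about $\alpha$, and we may take these four discs disjoint. On each, $f$ has an analytic inverse defined on an open disc of radius $\gg\theta^{40}$ about $0$. This gives (2).
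\end{proof}

Since $|\Theta(F)|_v\ll X^7$ at each infinite place, the product formula gives
\begin{equation}\label{outside}
\sum_{v\nmid\infty}n_v\log\Gamma_v(F)\ll\log X.
\end{equation}

\begin{lem}\label{det}
Let $\mathsf A_0,\mathsf A_1$ be $D\times D$ matrices over $\C_v$, with $\rank\mathsf A_0\le D'$. Suppose that the entries of their $i$-th rows are bounded by $R_i$ and $R_ie^{-\mu}$ respectively, where $\mu\ge0$. Then
\[
|\det(\mathsf A_0+\mathsf A_1)|_v\le\kappa_v^De^{-(D-D')\mu}\prod_iR_i,
\]
where $\kappa_v=2D$ if $v\mid\infty$ and $\kappa_v=1$ otherwise.
\end{lem}

\begin{proof}
Expand by multilinearity in the rows. Each nonzero term takes at least $D-D'$ rows from $\mathsf A_1$.
\end{proof}

\subsection{Restricting to regular forms}

Fix $\eps:=1/(100C)$. If $\Theta(F)\ne0$, let $m(F)$ be the largest divisor of $\Nm\Theta(F)$ composed of primes dividing $N$. Call $F$ \emph{regular} if $|\Theta(F)|_v\ge X^{7-\eps}$ for all $v\mid\infty$ and $m(F)\le X^\eps$.

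\begin{lem}\label{regular}
At most $X^{5n-\eps/(7n)+o(1)}$ forms in $\QQ(X)$ are irregular.
\end{lem}

\begin{proof}
For each integer $1\le s\le X$, every form in $\QQ(X)$ equals $F+s(U^4+V^4)$ for some $F\in\QQ(2X)$. So it suffices to show that, for fixed $F$, at most $X^{1-\eps/(7n)+o(1)}$ such $s$ give an irregular form.

The polynomial $g(s)=\Theta(F+s(U^4+V^4))$ has degree $7$ and leading coefficient $256$. If $|g(s)|_v<X^{7-\eps}$ at an infinite place, then $s$ is within $X^{1-\eps/7}$ of a root of $g$. This accounts for an acceptable number of $s$.

If the other condition fails, then $\Nm g(s)$ has a divisor $m'$, composed of primes dividing $N$, with $X^\eps<m'\le NX^\eps\le X$. There are $X^{o(1)}$ such $m'$. The polynomial $\Nm g\in\Z[s]$ has degree $7n$ and leading coefficient $2^{8n}$. If $p^e$ divides its value at $s$, then $s$ is within $p$-adic distance $|p^e/2^{8n}|_p^{1/(7n)}$ of one of its roots. So for each $m'$, the integer $s$ lies in one of at most $(7n)^{\omega(N)}$ residue classes to a modulus $\gg X^{\eps/(7n)}$. Now apply \eqref{smooth}.
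\end{proof}

\subsection{Decomposing the soluble forms into classes}\label{classes}

For each regular $N$-soluble $F\in\QQ(X)$, choose a solution $(u,w)$ of \eqref{soluble}. If $w=0$, then $a_0$ is a unit outside $S$, so $|\Nm a_0|\le m(F)\le X^\eps$. This is impossible, since regularity gives $|a_0|_v\gg X^{1-\eps}$ for all $v\mid\infty$. Hence $\beta:=u/w\in K$, and $|f(\beta)|_v=\|\beta\|_v^4$ for $v\notin S$. The product formula gives
\begin{equation}\label{total}
L(F)\le\sum_{v\in S}n_v\lambda_v(\beta)\le L(F)+\log5,\qquad L(F):=4h(\beta)+\log X.
\end{equation}

For an ordering $t_1,\dots,t_4$ of the roots of $f$, put
\begin{equation}\label{xi}
\xi_1=(t_2-t_3)(\beta-t_1),\quad\xi_2=(t_3-t_1)(\beta-t_2),\quad\xi_3=(t_1-t_2)(\beta-t_3).
\end{equation}
Then $\xi_1+\xi_2+\xi_3=0$. At a finite place not dividing $N\Nm\Theta(F)$, the roots are integral with unit differences, and $|\beta-t_j|=\|\beta\|$ for each $j$. So $-\xi_1/\xi_2$ and $1+\xi_1/\xi_2$ are units there, and the splitting field of $f$ is unramified over $K$ there. The roots have height $O(\log X)$, so Theorem \ref{baker} gives $L(F)\le X^{O(1)}$.

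The \emph{class} of $F$ consists of the following data:
\begin{itemize}
\item the integer $m=m(F)$;
\item the number $L=1.01^j\log X$, with $j\in\Z_{\ge0}$, for which $L\le L(F)<1.01L$;
\item for each $v\in S$, the number $\mu_v\ge0$ obtained by rounding $\lambda_v(\beta)$ down to a multiple of $L/(100\#S)$.
\end{itemize}
As $1/n\le n_v\le1$, we have
\begin{equation}\label{budget}
h(\beta)\le0.2525L,\qquad\sum_{v\in S}n_v\mu_v\ge0.99L,\qquad\sum_{v\in S}\mu_v\le2nL.
\end{equation}
There are $X^{o(1)}$ choices for $m$, then $O(\log X)$ for $L$, and then at most $2^{201n\#S}$ for $(\mu_v)$. So there are $X^{o(1)}$ classes.

Fix a class. For $v\in S$ put $\Gamma_v:=|m|_v^{-C}$ if $v$ is finite, and $\Gamma_v:=(CX^\eps)^C$ otherwise. Every $F$ in the class has $\Gamma_v(F)\le\Gamma_v$, and
\begin{equation}\label{inside}
\sum_{v\in S}n_v\log\Gamma_v\le0.02\log X+O(1).
\end{equation}
Set
\[
\eta:=\frac{10^{-6}}n,\qquad Y:=\lfloor X^\eta\rfloor,\qquad r:=\Big\lceil\frac{8nL}{\log X}\Big\rceil,\qquad d:=100r.
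\]
Since $L\ge\log X$, we have
\begin{equation}\label{dsize}
d\le900nL/\log X,\qquad d\log(2Y)\le0.002L,\qquad\log d=o(L).
\end{equation}
The common difference of our progressions will be
\[
q:=Nm^C\prod_{p\mid N}p^{e_p},\qquad e_p:=\Big\lceil\frac{\max_{v\mid p}\mu_v}{r\log p}\Big\rceil.
\]
By \eqref{budget}, $\prod_{v\in S}e^{\mu_v/r}\le X^{1/4}$. Hence $q\le N^2m^CX^{1/4}\le X^{1/3}$.

\begin{lem}[Gap principle]\label{gap}
Let $F$ belong to the class. Then $F_s:=F+qsV^4$ belongs to the class for at most $X^{o(1)}$ integers $0\le s<Y$, uniformly in $F$ and in the class.
\end{lem}

We begin the proof here and complete it in the next two subsections. Let $Y_v:=2Y$ for $v\mid\infty$ and $Y_v:=1$ otherwise. For $v\in S$, let $\rho_v:=e^{\mu_v/r}$ if $v$ is finite and $\rho_v:=4Ye^{\mu_v/r}$ otherwise. Then
\[
|q|_v\rho_v<X_v/\Gamma_v.
\]
For finite $v$ this follows from the definition of $q$. For infinite $v$ the left side is at most $4X^{7/12+\eta}$. By Lemma \ref{local}(2), the roots of $f(t)+qs$ are given by power series $\alpha_{v,1}(s),\dots,\alpha_{v,4}(s)$, bounded by $\Gamma_v$ on $|s|_v\le\rho_v$.

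Write $\phi^{[r]}$ for the sum of the terms of degree less than $r$ of a power series $\phi(s)$. If $\phi$ is bounded by $R$ on $|s|_v\le\rho_v$, Cauchy's estimate gives
\begin{equation}\label{trunc}
|\phi(s)-\phi^{[r]}(s)|_v\le Re^{-\mu_v}\qquad(|s|_v\le Y_v).
\end{equation}

Let $\beta_s$ be the solution chosen for $F_s$. By Lemma \ref{local}(1), at each $v\in S$ it is close to one of the four $\alpha_{v,j}(s)$. There are $4^{\#S}=X^{o(1)}$ patterns of indices. After relabelling, it therefore suffices to bound the size of a set $\Sigma$ of integers $s$ as in Lemma \ref{gap} for which
\begin{equation}\label{close}
|\beta_s-\alpha_{v,1}(s)|_v\le\Gamma_ve^{-\mu_v}\|\beta_s\|_v\qquad(s\in\Sigma,\ v\in S).
\end{equation}
Let $M$ be a large integer, depending only on $K$, to be chosen in \S\ref{large}.

\subsection{Medium solutions lie on a rational curve}

Suppose that $L\le M\log X$, so that $d\ll_M1$. Consider the matrix with $2d$ columns whose rows are
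\[
(1,s,\dots,s^{d-1},\ \beta_s,s\beta_s,\dots,s^{d-1}\beta_s),\qquad s\in\Sigma.
\]
We claim that it has rank less than $2d$.

For $v\notin S$, the entries of row $s$ are at most $\|\beta_s\|_v$. For $v\in S$, replace $\beta_s$ by $\alpha_{v,1}^{[r]}(s)$. The columns become values of polynomials of degree less than $d+r$, so the new matrix has rank at most $d+r$. Its entries are $\ll Y_v^d\Gamma_v$. By \eqref{trunc} and \eqref{close}, they differ from the old ones by $\ll Y_v^d\Gamma_ve^{-\mu_v}\|\beta_s\|_v$.

If a minor of size $2d$ were nonzero, then Lemma \ref{det} and the product formula, with \eqref{budget}--\eqref{dsize}, would give
\[
0.99(d-r)L\le2d\,(0.2525+0.002+0.02+o(1))L.
\]
This is false, as $d=100r$. The claim follows.

So there are $u,w\in K[s]$ of degree less than $d$, not both zero, with $u(s)=\beta_sw(s)$ on $\Sigma$. By Cramer's rule their coefficients may be taken to have height $O_M(\log X)$. Cancel their common factor, discarding fewer than $d$ elements of $\Sigma$, and clear denominators. By Gelfond's inequality for the height of a factor, we now have $u,w\in\OO_K[s]$, coprime in $K[s]$, with coefficients of height $O_M(\log X)$. We may assume that $\Sigma$ is still nonempty, and then $w\ne0$.

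Taking the norm of a resultant, we find a positive integer $N_1\le X^{O_M(1)}$ in the ideal $(u,w)$ of $\OO_K[s]$. For $s\in\Sigma$ and $v\nmid NN_1\infty$ we then have $\max(|u(s)|_v,|w(s)|_v)=1$. Hence the polynomial
\[
\Phi(s):=F(u(s),w(s))+qs\,w(s)^4
\]
takes a $v$-unit value at $s$, by \eqref{soluble} for $F_s$.

Now $\Phi$ is not constant. Since $a_0\ne0$, its degree is $4\deg u$ if $\deg u>\deg w$, and it is $4\deg w+1$ otherwise. Thus $\Nm\Phi\in\Z[s]$ is nonconstant of bounded degree. Its values on $\Sigma$ are nonzero, of size $X^{O_M(1)}$, and composed of primes dividing $NN_1$. By \eqref{smooth}, $\#\Sigma\le X^{o(1)}$.

\subsection{Large solutions of neighbouring equations repel}\label{large}

Suppose now that $L>M\log X$. We show that $\#\Sigma<M$. Assume otherwise, and shrink $\Sigma$ to have exactly $M$ elements. No implied constant in this subsection depends on $M$. Put
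\[
\ell:=1+\lceil100d/M\rceil.
\]

A \emph{branch} is an element $s_0\in\Sigma$ together with an ordering $t_1,\dots,t_4$ of the roots of $f(t)+qs_0$ in $\overline K$. A branch determines power series $t_j(s)\in\overline K[[s-s_0]]$ which are roots of $f(t)+qs$. It also determines \emph{constants} $\xi_1,\xi_2\in\overline K^\times$, given by \eqref{xi} with $\beta=\beta_{s_0}$ and the roots at $s_0$.

Let $\mathcal H$ be the $\overline K$-span of the $24d$ monomials
\[
s^at_1^{i_1}t_2^{i_2}t_3^{i_3},\qquad0\le a<d,\quad0\le i_j\le4-j.
\]
Consider the following linear system for $(G_1,G_2)\in\mathcal H^2$:
\begin{equation}\label{system}
\xi_1G_1+\xi_2G_2\equiv0\pmod{(s-s_0)^\ell}\qquad\text{along every branch.}
\end{equation}
Let $\mathsf A$ be its matrix in the monomial basis. It has $48d$ columns, and a row for each branch and each of the first $\ell$ Taylor coefficients. For large $M$, the next two lemmas contradict each other.

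\begin{lem}\label{zero}
If $M$ is large enough, then $\mathsf A$ has rank $48d$.
\end{lem}

\begin{proof}
Suppose that $(G_1,G_2)\ne0$ solves \eqref{system}. Let $\mathcal K$ be the splitting field of the irreducible polynomial $f(t)+qs$ over $\overline K(s)$, and let $g$ be its degree, so that $4\le g\le24$. By repeated Lagrange interpolation, the $24$ monomials $t_1^{i_1}t_2^{i_2}t_3^{i_3}$ are linearly independent as functions on the orderings of any four distinct elements of a field. So for some ordering of the roots in $\mathcal K$, the values $g_1,g_2\in\mathcal K$ of $G_1,G_2$ are not both zero. Fix this ordering. Each $s_0\in\Sigma$ is unramified in $\mathcal K$, and the $g$ places above it give $g$ different branches.

The $t_j$ are integral over $\overline K[s]$, and their polar divisors are bounded by the polar divisor $(s)_\infty$, which has degree $g$. So the polar divisors of $g_1,g_2$ are bounded by $(d+5)(s)_\infty$. Let $P(s)=\disc F_s$, a cubic polynomial. Each $P\,dt_j/ds=-qP/f'(t_j)$ is integral over $\overline K[s]$, and $d/ds$ does not increase the order of a pole above $\infty$. Hence
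\[
W:=P\cdot\Big(g_2\frac{dg_1}{ds}-g_1\frac{dg_2}{ds}\Big)
\]
has at most $g(2d+13)$ poles. By \eqref{system}, it vanishes to order at least $\ell-1$ at $gM$ places. Since $M(\ell-1)\ge100d$, we get $W=0$.

Thus $(g_1,g_2)=(c_1\psi,c_2\psi)$, where the constants $c_1,c_2$ are not both zero and $\psi\ne0$. The function $\psi$ has at most $24(d+5)<M\ell$ zeros. So for some $s_0\in\Sigma$ it has order less than $\ell$ at every place above $s_0$. Then \eqref{system} forces $c_1\xi_1+c_2\xi_2=0$ on all $g$ corresponding branches. In particular, $\xi_1/\xi_2$ takes the same value for two different orderings of the roots at $s_0$.

As a function of $\beta$, the ratio $-\xi_1/\xi_2$ is the M\"obius transformation taking $t_1,t_2,t_3$ to $0,\infty,1$. Different orderings give different transformations. So $\beta_{s_0}$ satisfies a nonzero equation of degree at most $2$, with coefficients of height $O(\log X)$. This gives $L\le4h(\beta_{s_0})+\log X\ll\log X$, which is false for large $M$.
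\end{proof}

\begin{lem}\label{small}
If $M$ is large enough, then $\mathsf A$ has rank less than $48d$.
\end{lem}

\begin{proof}
Fix a place $v$ and a $K$-embedding $\overline K\to\C_v$. We bound the entries of a row belonging to a branch at $s_0$.

First let $v\notin S$. Apply Lemma \ref{local}(2) to $F_{s_0}$. As $|q|_v\le1$, the series $t_j(s)$ are bounded by $\Gamma_v(F_{s_0})$ on $|s-s_0|_v<\Gamma_v(F_{s_0})^{-1}$. By Cauchy's estimate, the entries are at most
\[
\Gamma_v(F_{s_0})^{\ell+8}\|\beta_{s_0}\|_v.
\]

Now let $v\in S$. Each branch determines a permutation $\pi$ with $t_j(s)=\alpha_{v,\pi(j)}(s)$. Form a matrix $\mathsf A_0$ from $\mathsf A$ by making two replacements:
\begin{itemize}
\item replace each series $t_1^{i_1}t_2^{i_2}t_3^{i_3}$ by $\big(\alpha_{v,\pi(1)}^{i_1}\alpha_{v,\pi(2)}^{i_2}\alpha_{v,\pi(3)}^{i_3}\big)^{[r]}$;
\item in $\xi_1$ and $\xi_2$, replace $\beta_{s_0}$ by $\alpha_{v,1}(s_0)$.
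\end{itemize}
The unit disc about $s_0$ lies in $|s|_v\le Y_v$, so Taylor coefficients at $s_0$ are bounded by suprema on the latter disc. By \eqref{trunc} and \eqref{close}, the entries of $\mathsf A_0$ are $\ll Y_v^d\Gamma_v^8$, and those of $\mathsf A-\mathsf A_0$ are $\ll Y_v^d\Gamma_v^8e^{-\mu_v}\|\beta_{s_0}\|_v$.

To bound the rank of $\mathsf A_0$, consider together all rows with a given $\pi$, for all $s_0$. The first replacement sends $(G_1,G_2)$ linearly to a pair $(p_1,p_2)$ of polynomials of degree less than $d+r$, and this pair does not depend on $s_0$. So these rows have rank at most $2(d+r)$. If $\pi(1)$, $\pi(2)$ or $\pi(3)$ equals $1$, then the second replacement makes $(\xi_1,\xi_2)$ proportional to $(0,1)$, $(1,0)$ or $(1,-1)$ respectively. The rows then depend on only one of $p_2$, $p_1$, $p_1-p_2$, and have rank at most $d+r$. This holds for $18$ of the $24$ permutations. Hence
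\[
\rank\mathsf A_0\le(18+2\cdot6)(d+r)=30(d+r).
\]

Suppose that $\mathsf A$ has a nonzero minor of size $48d$. Lemma \ref{det} and the product formula, with \eqref{outside} and \eqref{budget}--\eqref{dsize}, give
\[
0.99(18d-30r)L\le48d\big((0.2525+0.002+o(1))L+O(\ell\log X)\big).
\]
The left side exceeds $17dL$, while $48\cdot0.2545<13$. Therefore
\[
L\ll\ell\log X\le2\log X+\frac{100d\log X}M\ll\frac LM.
\]
This is false for large $M$.
\end{proof}

Fix $M$ large enough for both lemmas. This completes the proof of Lemma \ref{gap}.

\begin{proof}[Proof of Proposition \ref{thue}]
Fix a class, with its integer $q$. Partition each coset of $\Z\,qV^4$ in the group of integral forms into blocks of $Y$ consecutive forms. Since $qY\le X$, a block meeting $\QQ(X)$ lies in $\QQ(2X)$. So there are $O(X^{5n}/Y)$ such blocks. By Lemma \ref{gap}, each contains at most $X^{o(1)}$ members of the class. Summing over the classes, we find at most $X^{5n-\eta+o(1)}$ regular $N$-soluble forms. Lemma \ref{regular} accounts for the rest.
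\end{proof}

\subsection{Conclusion of proof}\label{conclusion}

To $P=(x,y)\in E_{A,B}(K)$ attach Mordell's quartic
\[
F_P:=U^4-6xU^2V^2+8yUV^3-(3x^2+4A)V^4.
\]
Its classical invariants are $I=-48A$ and $J=-1728B$, and its discriminant is $256\Delta$, where $\Delta=-16(4A^3+27B^2)$. The line through $P$ of slope $t$ meets the curve again where the $x$-coordinate $z$ satisfies
\[
z^2+(x-t^2)z+(A+x^2+t^2x-2ty)=0.
\]
This quadratic has discriminant $F_P(t,1)$. So if $F_P$ has a zero in $\mathbb P^1(K)$, then $P\in2E(K)$.

The next lemma is a form of the reduction in \cite{BSD}. We include a proof because its constants must not depend on $N$.

\begin{lem}\label{descent}
There is an integer $c=c(K)\ge1$ with the following property. Let $E_{A,B}\in\FT$, and let $P\in E(\OO_K[1/N])$ lie outside $2E(K)$. Then there are a real $\tau\ge1$ and a $cN$-soluble form $F$ over $\OO_K$ with
\[
I(F)=-48c^2A,\qquad J(F)=-1728c^3B,\qquad|a_i|_v\ll T\tau^{i-2}\quad(v\mid\infty).
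\]
\end{lem}

\begin{proof}
The group $\PGL_2$ acts on the right by $F|g=(\det g)^{-2}F\circ g$, preserving $I$ and $J$. We first find, for every $v$, an element $g_v\in\PGL_2(K_v)$ such that $F_P|g_v$ has coefficients $\ll T_v$.

If $v$ is finite and $|x|_v\le1$, take $g_v=1$. If $v$ is infinite and $|x|_v\le2T$, use $T^{-1}F_P(T^{1/2}U,V)$. In the remaining cases put $t=y/x$ and $e=t^2-x=A/x+B/x^2$. Then $|t|_v^2\asymp|x|_v\ge T_v$ and $|e|_v\ll T_v^2/|x|_v$. A direct expansion gives
\[
F_P(U+tV,V)=U^4+4tU^3V+6eU^2V^2+4teUV^3+(e^2+4B/x)V^4.
\]
Replace $U$ by $\kappa U$ and divide by $\kappa^2$, where $\kappa=T_v/t$. All five coefficients are now $\ll T_v$.

We have $g_v=1$ for $v\nmid N\infty$, so $g=(g_v)\in\PGL_2(\mathbb A_K)$. By reduction theory \cite{Go}, there is a compact set $\Omega\subset\PGL_2(\mathbb A_K)$, depending only on $K$, such that we can write
\[
g=\gamma\,D_\tau\,\omega,\qquad\gamma\in\PGL_2(K),\quad\tau\ge1,\quad\omega\in\Omega.
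\]
Here $D_\tau$ is $\operatorname{diag}(\tau,1)$ at each infinite place and $1$ elsewhere. Thus $(F_P|\gamma)|D_\tau=(F_P|g)|\omega^{-1}$. It follows that $F_P|\gamma$ satisfies the stated archimedean bounds, and that its denominators divide a fixed integer $c$.

Enlarge $c$ so that $\omega_v\in\PGL_2(\OO_{K_v})$ for all $\omega\in\Omega$ and $v\nmid c\infty$. Then $\gamma\in\PGL_2(\OO_{K_v})$ for $v\nmid cN\infty$. Since $F_P(1,0)=1$, the form $F=c\,(F_P|\gamma)$ satisfies \eqref{soluble} at $\gamma^{-1}(1:0)$, with $cN$ in place of $N$. Finally $a_0\ne0$, because $F_P$ has no zero in $\mathbb P^1(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
We first discard the curves with nontrivial torsion. By Merel's theorem, such a curve has a point $(x,y)$ of prime order $p\ll1$. Then $x$ is a root of the $p$-division polynomial, or of the cubic if $p=2$. This polynomial has integer coefficients, is weighted homogeneous in $x,A,B$ with weights $1,2,3$, and has leading coefficient dividing $p$. So $x$ and $y$ have bounded denominators, with $|x|_v\ll T$ and $|y|_v\ll T^{3/2}$ for $v\mid\infty$. As $x,y,A$ determine $B$, we discard $O(T^{9n/2})$ curves.

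Fix $N\le T^{\eps/2}$, and suppose that a remaining curve has a point in $E(\OO_K[1/N])$. For finite $v$, the points with $|x|_v>1$ form a subgroup together with the origin. So if $2Q\in E(\OO_K[1/N])$ and $Q\in E(K)$, then $Q\in E(\OO_K[1/N])$. Since $E(K)$ is finitely generated and torsion-free, repeated halving gives a point to which Lemma \ref{descent} applies. The resulting form $F$ determines $(A,B)$. Moreover $\tau^2\ll T$, since $a_0$ is a nonzero algebraic integer.

Put $\sigma:=\delta_1/(20n)$, and consider first the curves with $\tau\in[\tau_0,2\tau_0]$, where $\tau_0\ge T^\sigma$. A box $|a_i|_v\ll T\tau_0^{i-2}$ has all sides $\gg1$, so it contains $O(T^{5n})$ integral forms. For each of these curves, such a box contains all the forms $F(U+bV,V)$ with $b\in\OO_K$ and $|b|_v\le\tau_0$ for $v\mid\infty$. These $\gg\tau_0^n$ forms have the same invariants, and they are distinct because $a_0\ne0$. Summing over dyadic $\tau_0$, we find that $O(T^{5n-n\sigma})$ curves have $\tau\ge T^\sigma$.

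For the other curves, $F\in\QQ(X)$ with $X\asymp T^{1+2\sigma}$, and $cN\le X^\eps$ for large $T$. By Proposition \ref{thue}, their number is
\[
\ll T^{(1+2\sigma)(5n-\delta_1)}\le T^{5n-\delta_1/2}.
\]
So for some $\delta_2>0$, uniformly in $N\le T^{\eps/2}$, only $O(T^{5n-\delta_2})$ curves have $E(\OO_K[1/N])\neq\emptyset$. Summing over $N\le T^\delta$, with $\delta=\frac12\min(\eps,\delta_2)$, proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{proofmain}

\begin{lem}\label{pointwise}
Fix $b>b_0$. Uniformly for $E\in\FT$ and $N\le T$,
\[
\#E(\OO_K[1/N])\le T^{o(1)}e^{b\rank E(K)}.
\]
\end{lem}

\begin{proof}
Let $P=(x,y)\in E(\OO_K[1/N])$, and let $t_1,\dots,t_4$ be the roots of $F_P(t,1)$. Away from $2N\Delta$ their differences are units, and the field they generate is unramified over $K$. By Theorem \ref{baker}, each ratio $(t_i-t_j)/(t_i-t_l)$ with distinct indices has height $T^{O(1)}$. Hence so does every ratio of two differences. The product of the twelve differences is $256\Delta$, so each difference has height $T^{O(1)}$. Since $48x=\sum_{i<j}(t_i-t_j)^2$, we get $\hat h(P)\ll h(x)+\log T\le T^{O(1)}$.

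Now apply Theorem \ref{HV}, with $S$ the set of places dividing $N\Delta\infty$. By \eqref{smooth}, the factor $O(1)^{\#S}$ is $T^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An isomorphism class occurring in $\FT$ has $H\le T^{n/2}$. Its models in $\FT$ are of the form $(u^4A,u^6B)$, with $u\in K^\times$ in an adelic box of volume $\asymp T^{n/2}/H$. So it has $O(T^{n/2}/H)$ such models. Theorem \ref{selmer} and dyadic summation give
\[
\Avg_{E\in\FT}\big(5^{\rank E(K)}\big)\ll1.
\]
Choose $k'$ with $k<k'<k_0$, and put $b=(\log5)/k'>b_0$. Let $\delta_0$ be the exponent in Theorem \ref{density}, and let $0<\delta\le\min(\delta_0,1)$. Summing Lemma \ref{pointwise} over $N\le T^\delta$ gives
\[
\Avg_{E\in\FT}\big((\#E\langle T^\delta\rangle)^{k'}\big)\le T^{k'\delta+o(1)}.
\]
By Theorem \ref{density}, $E\langle T^\delta\rangle$ is nonempty for a proportion $O(T^{-\delta_0})$ of the curves. H\"older's inequality therefore yields
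\[
\Avg_{E\in\FT}\big((\#E\langle T^\delta\rangle)^k\big)\le T^{k\delta-\delta_0(1-k/k')+o(1)}.
\]
This is $O(T^{-\delta})$ once $\delta$ is small enough.
\end{proof}

\begin{proof}[Proofs of the corollaries]
For fixed $S$ and large $T$ we have $E(\OO_{K,S})\subseteq E\langle T^\delta\rangle$, which gives Corollary \ref{fixed}.

The first assertion of Corollary \ref{primes} is Theorem \ref{density} for $K=\Q$. The second follows from it, because the product of the primes up to $z$ is at most $4^z\le e^{2z}$.

In Corollary \ref{schmidt}, (1) clearly implies (2). If the $k$-th moment is bounded, then every $E\in\FT$ has $\#E(\OO_{K,S})\ll_{k,S}T^{5n/k}$, so (2) implies (3). Finally, (3) and Theorem \ref{density} bound each positive moment by $T^{-\delta_0+o(1)}$, which gives (1).
\end{proof}

\end{document}
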